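\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\def\CP{\mathbf{CP}{}^{2}}
\def\CPb{\overline{\mathbf{CP}}{}^{2}}
\def\Z{\mathbf{Z}}
\def\C{\mathbf{C}}
\def\x{\times}
\def\o{\omega}
\def\sm{\smallsetminus}
\def\eu{\mathrm{e}}
\def\sign{\mathrm{sign}}
\def\SW{\mathrm{SW}}

\begin{document}

\title[Reverse engineering near the BMY line]{Reverse engineering 4-manifolds near the Bogomolov--Miyaoka--Yau line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $m\CP\#\,n\CPb$ has infinitely many irreducible smooth structures, both symplectic and nonsymplectic, whenever $m$ is odd and $n\le m\le 2n-55$. This is within an additive constant of the Bogomolov--Miyaoka--Yau bound $m\le 2n+1$. We prove the same result for spin manifolds, with a constant which we do not compute.
\end{abstract}
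\maketitle

\section{Introduction}

This paper carries the construction of infinite families of smooth $4$-manifolds to within a bounded distance of the Bogomolov--Miyaoka--Yau (BMY) line. Write $\chi=(\eu+\sign)/4$ and $c=2\eu+3\,\sign$. Following \cite{AHP}, say that a closed simply connected $4$-manifold has the {\it $\infty^2$-property} if its homeomorphism type contains infinitely many pairwise nondiffeomorphic irreducible symplectic manifolds, and infinitely many pairwise nondiffeomorphic irreducible manifolds with no symplectic structure. Our main result, Theorem~\ref{main}, is that
\[ (2\chi-1)\CP\#\,(10\chi-c-1)\CPb \ \text{ has the $\infty^2$-property if }\ 135\le c\le 9\chi-28. \]
The lower bound on $c$ is automatic when the signature is nonnegative. Theorem~\ref{spin} is the spin version. The inequality $c\le9\chi$ holds for surfaces of general type and is conjectured for simply connected symplectic manifolds. If the conjecture is true, only the additive constants in these theorems can be improved.

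Fintushel, Park and Stern \cite{FPS} introduced reverse engineering and used it to obtain infinitely many smooth structures on $\CP\#\,3\CPb$ and on a sequence of larger manifolds of negative signature. Minimal symplectic manifolds filling the region $0\le c<8\chi$ were then found in \cite{ABBKP,AP}. Together with Theorem~\ref{main}, they realize every lattice point with $0\le c\le 9\chi-28$. For signature zero see \cite{BH,B} and the recent announcement \cite{Pen} of exotic symplectic $S^2\x S^2$ and $\CP\#\,\CPb$. In positive signature, simply connected examples with $c/\chi\to9$ were given by Stipsicz \cite{St} and by Roulleau and Urz\'ua \cite{RU}. Regions with the $\infty^2$-property were obtained in \cite{AHP,ASY} and, for spin manifolds, in \cite{FHP}. For small signature some of these results are better than ours. As far as we know, however, in all previous simply connected families $9\chi-c$ tends to infinity with the signature.

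The closest work to our construction concerns the Cartwright--Steger surface. Vidussi \cite{V} used branched covers of its cyclic covers to produce irregular surfaces near the BMY line. Rito and Roulleau \cite{RR} built a tower of triple covers of its quotient by $\Z_3$, with resolutions on the line $c=9\chi-18$. They checked that the first few are simply connected and conjectured that all are. From them we take the idea that such covers stay near the line because the number of singular points stays bounded.

As in \cite{FPS} there are three steps: find a model, kill its fundamental group, and vary the Seiberg--Witten invariant by surgery along a torus. We treat the last two steps in \S2. The fundamental group is killed by a single symplectic sum, and all we need to know about it is that it is carried by a surface and has cyclic abelianization. In \S3 we construct models with $c=9\chi-22$ for {\it every} $\chi\ge14$, in which the carrying surface has genus $6$. We prove the main theorem in \S4 and treat spin manifolds in \S5. We have not been able to reach the whole range $c<9\chi$.

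\section{Reverse engineering along a surface}

We first recall some facts about symplectic sums \cite{G}. Let $S\subset Y$ and $S'\subset Z$ be symplectic surfaces of genus $g\ge1$ with $S^2+S'^2=0$. After rescaling, any orientation-preserving identification of $S$ with $S'$ gives a symplectic manifold $M=Y\#_SZ$ with
\begin{equation}\label{sum}
\chi(M)=\chi(Y)+\chi(Z)+g-1,\qquad c(M)=c(Y)+c(Z)+8(g-1).
\end{equation}
By Usher's theorem \cite{U}, $M$ is minimal if neither $Y\sm S$ nor $Z\sm S'$ contains a symplectic sphere of square $-1$ and neither summand is an $S^2$-bundle.

The two halves of $M$ meet in a circle bundle $P\to S$. The part of $P$ over a nonseparating simple loop $\gamma$ is a Lagrangian {\it rim torus} $R$. Up to homotopy, $M\sm R$ is the union of the two halves along the connected manifold $P\sm R$. If $R$ is nonzero in real homology, it becomes symplectic after a small perturbation of the form \cite[Lemma 1.6]{G}.

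Call a symplectic torus $T$ of square $0$ in a simply connected manifold $M$ {\it good} if $H_1(M\sm T;\Z)=0$ and some nonseparating simple loop on $T$ has a pushoff which is nullhomotopic in $M\sm T$. The first condition says that $[T]$ is primitive. We do not require $M\sm T$ to be simply connected.

\begin{thm}\label{kill}
Let $S\subset Y$ and $S'\subset Z$ be as above, with $g\ge3$. Suppose that
\begin{enumerate}
\item $\pi_1(S)\to\pi_1(Y)$ is onto, $H_1(Y;\Z)$ is cyclic, and some embedded sphere meets $S$ transversely in a single point;
\item $\pi_1(Z)\cong\Z^4$ and $\pi_1(S')\to\pi_1(Z)$ is onto.
\end{enumerate}
Then the gluing can be chosen so that $Y\#_SZ$ is simply connected and contains a good torus.
\end{thm}

Using a sphere to kill a meridian, and a blown-up $4$-torus to make generators commute, are familiar devices; see \cite{ABBKP,AP}. The gluing is chosen by means of the action on primitive classes, as in \cite{APSY}.

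\begin{proof}
A surjection from $\Z^{2g}$ to a cyclic group lifts to a surjection to $\Z$. So there is a primitive class $u\in H_1(S)$ such that $H_1(S)\to H_1(Y)$ is the map $x\mapsto x\cdot u$ followed by a surjection $\Z\to H_1(Y)$. Similarly, $H_1(S')\to H_1(Z)$ is given by $x\mapsto(x\cdot v_1,\dots,x\cdot v_4)$, where $v_1,\dots,v_4$ extend to a basis $v_1,\dots,v_{2g}$ of $H_1(S')$. The mapping class group acts transitively on primitive classes. Identify $S$ with $S'$ so that $u=v_5$, and let $R$ be the rim torus over a simple loop $\gamma$ representing $v_6$.

The punctured sphere shows that the fiber of $P$ is nullhomotopic in $Y\sm S$. Van Kampen's theorem therefore gives
\[ \pi_1(M)=\pi_1(Y)*_{\pi_1(S)}\pi_1(Z),\qquad \pi_1(M\sm R)=\pi_1(Y)*_{\pi_1(S\sm\gamma)}\pi_1(Z), \]
where both expressions denote pushouts. The first group is a quotient of $\pi_1(Z)$ by (1), so it is abelian. The image of $H_1(S\sm\gamma)$ in $H_1(S)$ is $v_6^\perp$, and $x\mapsto(x\cdot v_1,\dots,x\cdot v_5)$ maps $v_6^\perp$ onto $\Z^5$. Hence $H_1(M\sm R)=0$, and so $H_1(M)=0$ and $\pi_1(M)=1$. Finally, a fiber of $P$ lying in $R$ pushes off to a nearby fiber, which is nullhomotopic in $M\sm R$. Thus $R$, made symplectic, is good.
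\end{proof}

The next two lemmas are standard when the complement of the torus is simply connected. We check that a good torus is enough.

\begin{lem}\label{knot}
A simply connected minimal symplectic $4$-manifold $M$ with $b^+>1$ which contains a good torus $T$ has the $\infty^2$-property.
\end{lem}

\begin{proof}
For a knot $\kappa$, form the knot surgery manifold
$M_\kappa=(M\sm\nu T)\cup S^1\x(S^3\sm\nu\kappa)$ of \cite{FS1}. Glue the longitude of $\kappa$ to the meridian of $T$, and the meridian of $\kappa$ to the nullhomotopic pushoff. The knot group then dies, hence so does the meridian of $T$, and $\pi_1(M_\kappa)=1$. Collapsing the knot exterior to a solid torus gives a homology equivalence $M_\kappa\to M$. So $M_\kappa$ is homeomorphic to $M$ \cite{F}. If $\kappa$ is fibered then $M_\kappa$ is symplectic. Since $T$ is homologically essential,
\[ \SW_{M_\kappa}=\SW_M\cdot\Delta_\kappa(t^2), \]
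where $t$ is the group ring element given by $[T]$ \cite{FS1,FS2}.

Let $K$ be the canonical class of $M$. By Taubes \cite{T1,T2}, $M$ has simple type, $\SW_M(K)=\pm1$, and $K$ is the unique basic class on which the symplectic form is maximal. Let $at^h$ be the top term of the symmetrized polynomial $\Delta_\kappa$. The convex hull of the basic classes of $M_\kappa$ is the sum of the hull for $M$ and the segment $[-2hT,2hT]$. The invariant at each of its vertices is divisible by $a$, and at the vertex $K+2hT$ it is $\pm a$.

The $(2,2h+1)$ torus knots thus give symplectic manifolds which are distinguished by the number of lattice points in the hull. The twist knots with $a\ge2$ give manifolds which are distinguished by the greatest common divisor of the invariants at the vertices. These are not symplectic, since a canonical class would be a vertex with invariant $\pm1$.

If $M_\kappa$ were reducible, it would have a negative definite summand with $b_2>0$. The blowup formula \cite{KMT} would then give a basic class differing from $K+2hT$ by a class of square $-4$. All basic classes are orthogonal to $T$ by the adjunction inequality, so $M$ would have a basic class $K-2A$ with $A^2=-1$. But $M$ is minimal, so by \cite{T2} the class $A$ is represented by an embedded symplectic surface whose components have nonnegative square. This is a contradiction.
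\end{proof}

\begin{lem}\label{add}
Let $T\subset M$ be a good torus, and let $T'\subset N$ be a symplectic torus of square $0$ with $\pi_1(N\sm T')=1$. Then any sum of $M$ and $N$ along these tori is simply connected and contains a good torus.
\end{lem}

\begin{proof}
The group of the sum is a quotient of $\pi_1(M\sm T)$ in which the meridian dies, so it is trivial. The complement of a parallel copy of $T$ is obtained by attaching $M\sm\nu T$ and $N\sm\nu T'$ to two boundary components of $T^2\x(\text{pair of pants})$. These two components generate the homology of that piece, so $H_1$ of the complement vanishes. Every loop on the $T^2$ factor is nullhomotopic in $N\sm\nu T'$.
\end{proof}

\section{Models near the BMY line}

Let $\o=e^{2\pi i/3}$, and let $X$ be the Cartwright--Steger surface \cite{CS}. We use the following facts. The first two are in \cite{CKY}. For the third see \cite{KY,Ri} and the summary in \cite{Sz}.
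\begin{itemize}
\item[(X1)] $X$ is the quotient of the ball by a torsion-free cocompact arithmetic lattice of simple type. It has $\eu(X)=3$, $K_X^2=9$ and $H_1(X;\Z)=\Z^2$. The Albanese map $\alpha:X\to E=\C/\Z[\o]$ has connected fibers of genus $19$.
\item[(X2)] $X$ has an automorphism $\tau$ of order $3$ covering $z\mapsto\o z$. It has three fixed points over each of the points $p_0=0$ and $p_1,p_2=\pm(2+\o)/3$. Those over $p_0$ have type $\frac13(1,1)$, and the other six have type $\frac13(1,2)$.
\item[(X3)] The fibers over $p_0,p_1,p_2$ are smooth. There are exactly three singular fibers, each irreducible with one node.
\end{itemize}
Thus at a fixed point, $\tau$ acts on the tangent line of the fiber by $\o$ over $p_0$, and by $\o^2$ over $p_1$ and $p_2$. We write $F$ for a general fiber.

\begin{lem}\label{X}
{\rm(a)} Every irreducible curve $D\subset X$ satisfies $F\cdot D\le10\,K_X\cdot D$.

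{\rm(b)} The group of coinvariants of $H_1(F;\Z)$ under the monodromy of $\alpha$ is cyclic.
\end{lem}

\begin{proof}
(a) Put $k=K_X\cdot D>0$. A curve in a ball quotient has genus at least $2$, so $D^2\ge2-k$. The classes $F-4K_X$ and $D-\frac k9K_X$ are orthogonal to $K_X$, and $(F-4K_X)^2=-144$. By the Hodge index theorem,
\[ F\cdot D-4k\le12\sqrt{k^2/9+k-2}\le6k. \]
The last inequality holds because $5k^2-36k+72>0$ for all $k$.

(b) Let $E^\circ$ be the set of regular values, let $X^\circ=\alpha^{-1}(E^\circ)$, and let $A$ be the group of coinvariants. Since $E^\circ$ is a torus with three punctures, $H_1(X^\circ)\cong A\oplus\Z^4$. The kernel of the surjection $H_1(X^\circ)\to H_1(X)=\Z^2$ is generated by the meridians of the three singular fibers. So $A\oplus\Z^4$ is generated by five elements, and $A$ is cyclic.
\end{proof}

Our models come from changing the base of $\alpha$ equivariantly. The quotient $E/\Z_3$ is the double of an equilateral triangle of side $1/\sqrt3$, with vertices $\bar p_0,\bar p_1,\bar p_2$. A connected bipartite graph in $S^2$ with $N$ edges determines a branched cover $S^2\to E/\Z_3$ of degree $N$, for which the graph is the preimage of the side $\bar p_1\bar p_2$. White vertices go to $\bar p_1$, black vertices to $\bar p_2$, and centers of faces to $\bar p_0$. The local degree is the valence at a vertex, and half the number of sides at the center of a face.

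Suppose that all local degrees are at most $3$, and that not all equal $3$. Let $B$ be the normalization of $S^2\x_{E/\Z_3}E$. It is a connected curve with an action of $\tau$ and an equivariant map $f:B\to E$ of degree $N$, and $B/\Z_3=S^2$. In local coordinates one sees the following.
\begin{itemize}
\item A point of local degree $3$ gives a free orbit, at which $f$ is unramified.
\item A point of local degree $1$ gives a fixed point, at which $f$ is unramified and $\tau$ rotates by $\o$.
\item A point of local degree $2$ gives a fixed point, at which $f$ has the form $z=w^2$ and $\tau$ rotates by $\o^2$.
\end{itemize}
The map $f$ has no other ramification. By (X3), the surface $W=X\x_EB$ is smooth, and $\tau$ acts on it diagonally.

We will also use Nori's lemma \cite[Lemma 1.5]{N}. If a smooth surface $Y$ fibers over a curve $B'$ with compact connected fibers, each having a component of multiplicity one, then $\pi_1(F)\to\pi_1(Y)\to\pi_1(B')\to1$ is exact.

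\begin{thm}\label{model}
For each $\ell\ge6$ there is a minimal surface $Y_\ell$ of general type with $\chi=\ell+8$ and $c=9\ell+50$, whose first homology group is cyclic. It contains four disjoint configurations $C\cup E_1\cup E_2\cup E_3$. Here $C$ is a smooth curve of genus $6$ and square $-1$, and the $E_i$ are disjoint spheres of square $-3$, each meeting $C$ transversely once. The map $\pi_1(C)\to\pi_1(Y_\ell)$ is onto.
\end{thm}

\begin{proof}
Draw $\ell+1$ parallel circles on $S^2$, each with one white and one black vertex. Join the black vertex of each circle to the white vertex of the next by an arc. This graph has $N=3\ell+2$ edges. One white and one black vertex have valence $2$, and all others have valence $3$. Two faces are bigons, and the other $\ell$ are hexagons.

So $\tau$ has four fixed points on $B$: two unramified points over $p_0$, and one simple ramification point over each of $p_1$ and $p_2$. In particular $B$ has genus $2$. There are twelve fixed points on $W$. At the six over $p_0$ the derivative of $\tau$ is $\o\cdot\mathrm{Id}$, and at the other six it is $\o^2\cdot\mathrm{Id}$. Blow up these twelve points to get $\widehat W$, with exceptional curves $\widehat E_i$. The quotient $Y=Y_\ell=\widehat W/\Z_3$ is smooth, and $q:\widehat W\to Y$ is totally ramified along the $\widehat E_i$.

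The surface $Y$ fibers over $S^2$. Four of its fibers have the form $3C+E_1+E_2+E_3$, and the rest are copies of fibers of $\alpha$. Here $E_i=q(\widehat E_i)$ has square $-3$. The curve $C$ is the quotient of a genus $19$ curve of square $-3$ by an action with three fixed points, so it has genus $6$ and square $-1$. By Nori's lemma $\pi_1(F)\to\pi_1(Y)$ is onto. We may take $F$ in a regular neighborhood of $C\cup E_1\cup E_2\cup E_3$, so $\pi_1(C)\to\pi_1(Y)$ is onto as well.

Next we compute the characteristic numbers. Let $\tilde f:W\to X$ be the projection. Numerically $K_W=\tilde f^*K_X+2F$, and so
\[ K_W^2=9N+144,\qquad \eu(W)=(-2)(-36)+3N=3N+72. \]
We have $q^*K_Y=K_W-\sum\widehat E_i$, where $K_W$ is pulled back to $\widehat W$. Hence
\[ K_Y^2=\tfrac13(K_W^2-12)=3N+44,\qquad \eu(Y)=\tfrac13(\eu(W)-12)+24=N+44. \]
This gives $c=9\ell+50$ and $\chi=\ell+8$.

To see that $K_Y$ is nef, note first that $q^*K_Y\cdot\widehat E_i=1$. For any other curve we must show that its image $D\subset W$ satisfies $K_W\cdot D\ge\mu$, where $\mu$ is the sum of the multiplicities of $D$ at the twelve fixed points. If $D$ is a fiber, then $K_W\cdot D=36$ and $\mu\le3$. Otherwise put $d=F\cdot D$. The fixed points lie on four fibers, so $\mu\le4d$. The pullback under $\tilde f$ of a fiber of $\alpha$ is numerically $NF$, so Lemma~\ref{X}(a) gives
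\[ K_W\cdot D\ge\tfrac{N}{10}\,d+2d\ge4d, \]
because $N\ge20$. Thus $Y$ is minimal and of general type.

It remains to show that $H_1(Y)$ is cyclic. The center of one bigon is joined to a bivalent vertex by an arc which maps homeomorphically onto a side of the triangle. Lift this arc to an arc $a\subset B$. Its endpoints are fixed by $\tau$, so $a-\tau a$ is a cycle. Its image in $H_1(E)=\Z[\o]$ is $(1-\o)v$ with $|v|=1/\sqrt3$, which is a unit. The image of $f_*$ is invariant under $\o$, so $f_*:H_1(B)\to H_1(E)$ is onto.

It follows that $\pi_1(f^{-1}(E^\circ))\to\pi_1(E^\circ)$ is onto. Indeed, its image determines a finite cover of $E^\circ$ through which $f$ factors. Since $f$ is unramified over the punctures, this extends to an unramified cover of $E$ through which $f$ factors, and such a cover must be trivial. Hence $W\to B$ has the same monodromy group as $\alpha$. By Lemma~\ref{X}(b), the image of $H_1(F)$ in $H_1(W)=H_1(\widehat W)$ is cyclic, and this image maps onto $H_1(Y)$.
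\end{proof}

\section{Fake $m\CP\#\,n\CPb$'s}

To apply Theorem~\ref{kill} we need genus $6$ surfaces of small positive square in blowups of the $4$-torus. Each blowup moves the result one unit further from the BMY line, so the important case of the next lemma is $k=1$. It uses the classical genus $2$ curve with a sextuple point in its Jacobian.

\begin{lem}\label{torus}
For $1\le k\le9$, the manifold $Z_k=T^4\#\,k\CPb$ contains a symplectic surface $S'$ of genus $6$ and square $1$, $2$ or $3$, such that $\pi_1(S')\to\pi_1(Z_k)$ is onto and $Z_k\sm S'$ contains no sphere of square $-1$.
\end{lem}

\begin{proof}
In each case we take a configuration of curves in an abelian surface, blow up $k$ of its points, and smooth the remaining nodes symplectically. The configuration will contain two elliptic curves which generate $H_1(T^4)$, and this gives surjectivity on $\pi_1$. Since $T^4$ is aspherical, a sphere of square $-1$ represents an exceptional class up to sign, so it meets $S'$. Once the genus is known to be $6$, the adjunction formula gives $S'^2=10-\sum m_i$, where the $m_i$ are the multiplicities of the points blown up.

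{\it The cases $k=1,2$.} Let $\Theta$ be the genus $2$ curve $y^2=x^6+1$, with hyperelliptic involution $\iota$ and Jacobian $J$. Define $\varphi:\Theta\to J$ by $\varphi(p)=[p-\iota p]$. This is twice an Abel--Jacobi map, so it is an immersion whose Gauss map is the canonical map. We have $\varphi(p)=\varphi(p')$ exactly when $2p\sim2p'$. Hence the only singularity of $\varphi(\Theta)$ is an ordinary sextuple point at $0$, the image of the Weierstrass points.

Let $s\ne\iota$ be an involution of $\Theta$. Then $\pi:\Theta\to\Theta/s$ is a ramified double cover of an elliptic curve, so it is onto on $H_1$. The kernel $T_s$ of $\pi_*:J\to J(\Theta/s)$ is therefore a connected elliptic curve, and $H_1(T_s)\supset(1-s)H_1(\Theta)$. The point $\varphi(p)$ lies on $T_s$ exactly when $\iota p=p$ or $\iota p=sp$. This happens at the six Weierstrass points and at the two fixed points of $s\iota$. Point stabilizers are cyclic, so these eight points are distinct and none is fixed by $s$. The critical points of $\pi_*\varphi$ are the fixed points of $s$, so all eight intersections are transverse.

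Now take
\[ s(x,y)=(1/x,\,y/x^3),\qquad\rho(x,y)=(\o x,-y),\qquad s'=s\rho. \]
Both $s$ and $s'$ are involutions different from $\iota$. The eigenvalues of $\rho$ on holomorphic $1$-forms are $-\o$ and $-\o^2$, so $1-\rho=-\rho^2$ is invertible on $H_1(\Theta;\Z)$. The identity $(1-s)s'+(1-s')=1-\rho$ then shows that $H_1(T_s)+H_1(T_{s'})=H_1(J)$. Thus $J=T_s\x T_{s'}$, and the two elliptic curves meet only at $0$.

So $\varphi(\Theta)\cup T_s\cup T_{s'}$ has an ordinary point of multiplicity $8$ at the origin and four other nodes, two on each elliptic curve. Blowing up the origin and smoothing the nodes gives a connected surface of genus $2+1+1+2=6$ and square $2$. For $k=2$, blow up one smooth point as well.

{\it The cases $3\le k\le9$.} In $E\x E$ let $H_i=E\x\{x_i\}$ and $V_i=\{x_i\}\x E$, where the $x_i$ are distinct, and let $\Delta$ be the diagonal. Use the following configurations.
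\[
\begin{array}{c|l|l|c|c}
k&\text{curves}&\text{singular points blown up}&\text{smooth points}&S'^2\\ \hline
3,4,5&H_1,H_2,V_1,V_2,V_3,\Delta&\text{both triple points}&k-2&6-k\\
6,7,8&H_1,H_2,V_1,V_2,V_3&H_1\cap V_1&k-1&9-k\\
9&H_1,V_1,\dots,V_5&\text{none}&9&1
\end{array}
\]
The fourth column gives the number of smooth points blown up. In each row what remains is a connected union of tori with five nodes, and its smoothing has genus $6$.
\end{proof}

\begin{thm}\label{main}
Let $\chi$ and $c$ be integers with $135\le c\le9\chi-28$. Then $(2\chi-1)\CP\#\,(10\chi-c-1)\CPb$ has the $\infty^2$-property. In particular, $m\CP\#\,n\CPb$ has the $\infty^2$-property whenever $m$ is odd and $n\le m\le2n-55$.
\end{thm}

\begin{proof}
Write $c=9\ell+90-k$ with $1\le k\le9$. Then $\ell\ge6$, and the inequality $c\le9\chi-28$ says that $\chi\ge\ell+13$.

Take $S'\subset Z_k$ from Lemma~\ref{torus}. Choose a K\"ahler form on $Y_\ell$ and one of the four configurations of Theorem~\ref{model}. The curves $C$, $C\cup E_1$ and $C\cup E_1\cup E_2$ smooth to symplectic surfaces of genus $6$ and squares $-1$, $-2$ and $-3$. Let $S$ be the one with $S^2=-S'^2$. It carries $\pi_1(Y_\ell)$, and the sphere $E_3$ meets it transversely once.

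Theorem~\ref{kill} now gives a simply connected sum $M=Y_\ell\#_SZ_k$ which contains a good torus. By \eqref{sum},
\[ \chi(M)=\ell+13,\qquad c(M)=(9\ell+50)-k+40=c. \]
A minimal surface of general type is symplectically minimal \cite{HK}, so $M$ is minimal by Lemma~\ref{torus} and Usher's theorem.

Next, sum along good tori with $\chi-\ell-13$ copies of the rational elliptic surface $E(1)$. The complement of a fiber in $E(1)$ is simply connected and contains no symplectic sphere of square $-1$. By Lemma~\ref{add} and Usher's theorem, the result is simply connected and minimal and contains a good torus. It has invariants $(\chi,c)$, and $b^+=2\chi-1>1$. The spheres of square $-3$ in the other three configurations survive, so its intersection form is odd. Freedman's theorem \cite{F} identifies its homeomorphism type, and Lemma~\ref{knot} gives the $\infty^2$-property.

For the last statement, put $m=2\chi-1$ and $n=10\chi-c-1$. The inequalities $n\le m\le2n-55$ become $8\chi\le c\le9\chi-28$, and they force $c\ge224$.
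\end{proof}

\section{Fake spin manifolds}

By Rokhlin's theorem, a spin manifold with integral $\chi$ satisfies $c\equiv8\chi\pmod{16}$. Near the BMY line this is the only restriction.

\begin{thm}\label{spin}
There is a constant $C_0$ such that every pair of integers with $8\chi\le c\le9\chi-C_0$ and $c\equiv8\chi\pmod{16}$ is realized by a simply connected spin $4$-manifold with the $\infty^2$-property.
\end{thm}

\begin{proof}
We first replace $X$ by a spin cover. Let $\Pi=\pi_1(X)\subset PU(2,1)$. Stover and Urz\'ua \cite{SU} proved that the preimage of a cocompact arithmetic lattice of simple type in any connected cover of $PU(2,1)$ is residually finite. Hence the connected double cover splits over a subgroup $\Pi'\subset\Pi$ of finite index. The unitary frame bundle of the corresponding cover $X'$ of $X$ is $\Pi'\backslash PU(2,1)$, so the splitting gives a spin structure on $X'$.

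Choose a lift of $\tau$ to the ball which fixes a point over $p_0$. After shrinking $\Pi'$ we may assume that this lift normalizes it. Then $\tau$ acts on $X'$ with a fixed point. Let $d$ be the degree of $X'\to X$, so that $\eu(X')=3d$ and $K_{X'}^2=9d$. The Albanese map lifts to $\alpha':X'\to E'=\C/\alpha_*(\Pi')$. By Nori's lemma for $\alpha$, the fibers of $\alpha'$ are connected unramified covers of fibers of $\alpha$. Let $g$ be the genus of the general one. The lattice $\alpha_*(\Pi')$ is an ideal in $\Z[\o]$, so $E'$ is again a hexagonal torus. The fiber over $0\in E'$ is smooth and contains $r\ge1$ fixed points, at each of which the derivative of $\tau$ is $\o\cdot\mathrm{Id}$.

We now make a base change of $\alpha'$ as in \S3. For $t\ge0$, draw $t+1$ parallel circles on $S^2$, each with six vertices of alternating colors. Join the black vertices of each circle to the white vertices of the next by three disjoint arcs. Join the white vertices of the first circle to a new black vertex, and the black vertices of the last circle to a new white vertex. This graph is trivalent and has $N=9t+12$ edges. Six of its faces are squares, and the rest are hexagons.

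The fixed points of $\tau$ on $B$ are therefore six simple ramification points over $0$. The canonical class of $W=X'\x_{E'}B$ is the pullback of $K_{X'}$ plus six fibers, so $W$ is spin. There are $6r$ fixed points on $W$, each with eigenvalues $\o$ and $\o^2$. Thus $W/\Z_3$ has $6r$ singularities of type $A_2$. Let $Y'_t$ be its minimal resolution.

The smooth part of $W/\Z_3$ is spin because it has a spin cover of odd degree. The $A_2$ plumbings are spin, and their boundaries have a unique spin structure. So $Y'_t$ is spin. As in \S3, $\eu(Y'_t)-dN$ and $c(Y'_t)-3dN$ are independent of $t$. Hence increasing $t$ by one adds $(3d,27d)$ to $(\chi,c)$. Every fiber of $Y'_t\to S^2$ has a component of multiplicity one: in the six special fibers each $A_2$ chain has multiplicities $2$ and $1$.

To kill the fundamental group we use the spin elliptic surface $E(2g)$, fibered with a section and a fiber of type $I_2$. Smoothing the union of the section and $g$ regular fibers gives a symplectic surface $\Sigma_g$ of genus $g$ and square $0$. One component of the $I_2$ fiber meets it once, so its complement is simply connected. A sum of spin manifolds along surfaces of square $0$ is spin for a suitable choice of framing \cite[Proposition 1.2]{G}, and we always make such a choice.

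Let $M_t$ be the sum of $Y'_t$ with two copies of $(E(2g),\Sigma_g)$ along two regular fibers. By Nori's lemma, the group of the complement of the two fibers in $Y'_t$ is generated by either one of its boundary components. So both sides of the second neck are simply connected. It follows that $M_t$ is simply connected, and that a rim torus in this neck has simply connected complement and is good. The invariants of $M_t$ have the form
\[ (\chi_t,c_t)=(\chi_0+3dt,\ c_0+27dt). \]
For the same reason, $Q=E(4)\#_{\Sigma_2}E(4)$ is a simply connected spin manifold containing a symplectic torus of square $0$ with simply connected complement. Its invariants are $(\chi,c)=(9,8)$.

Take $C_0\ge\max\{c_0,\ 9\chi_0-c_0+250d,\ 2\}$, and let $(\chi,c)$ be as in the statement. Then $\chi\ge C_0$, so $c\ge c_0$. Choose the largest $t$ with $c_t\le c$, and write $c-c_t=8j$ with $0\le8j<27d$. Summing $M_t$ with $j$ copies of $Q$ along tori gives a spin manifold with invariants $(\chi_t+9j,\,c)$. Since
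\[ 9(\chi_t+9j)-c=9\chi_0-c_0+73j\le C_0\le9\chi-c, \]
the difference $\chi-\chi_t-9j$ is nonnegative, and it is even by Rokhlin's theorem. Each further sum with a $K3$ surface along a fiber adds $(2,0)$, so we reach $(\chi,c)$. By Lemma~\ref{add} the result is simply connected and contains a good torus. It is minimal because it is spin, and Lemma~\ref{knot} applies.
\end{proof}

The statement one would like is that every $m\CP\#\,n\CPb$ with $m$ odd and $n\le m\le2n-1$ has infinitely many irreducible smooth structures. Theorem~\ref{main} leaves undecided the $27$ lines $1\le9\chi-c\le27$, and says nothing about the BMY line itself. In our constant $28$, the twelve quotient singularities account for $16$, the branching of $B\to E$ for $6$, and the sum with $Z_1$ for $6$. We do not know how to remove any of these losses. We also do not know the degree of a spin cover of $X$, which would be needed to make $C_0$ explicit.

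\end{document}
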